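\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheoremstyle{intro}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ \bfseries #3}}
\theoremstyle{intro}
\newtheorem{thm-intro}{Theorem}

\def\g{\mathfrak{g}}
\def\t{\mathfrak{t}}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Spin{\mathrm{Spin}}
\def\O{\mathcal{O}}
\def\N{\mathcal{N}}
\def\d{\mathrm{d}}
\def\i{\mathrm{i}}
\def\zn{\mathbb{Z}}
\def\qn{\mathbb{Q}}
\def\rn{\mathbb{R}}
\def\cn{\mathbb{C}}
\def\Oc{\mathbb{O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
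\DeclareMathOperator{\Pic}{Pic}

\title{Stable harmonic surfaces in compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the compact symmetric spaces that receive a non-constant stable harmonic map from some compact Riemann surface. Among the irreducible simply connected spaces, the twistorial classification of stable two-spheres by Burstall, Rawnsley and Salamon persists in all genera only for the Hermitian ones and for a short list containing the Cayley plane and $G_2$. All the others receive null-homotopic stable harmonic maps with arbitrarily dense image, defined on finite covers of any given surface of genus at least two. We also show that the $2$-connected groups $E_6$, $E_7$ and $E_8$ contain closed embedded minimal surfaces which are stable for the area and whose Jacobi fields all come from isometries.
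\end{abstract}

\maketitle

\section{Introduction}

This paper is about stable harmonic maps from compact Riemann surfaces of arbitrary genus into compact symmetric spaces. Twistor theory aims to describe harmonic maps of surfaces by holomorphic data. It does so for all two-spheres in inner symmetric spaces \cite{BR}, and for nilconformal maps of any genus into the classical inner spaces \cite{SW1}, into $G_2/\SO(4)$ \cite{SW2} and, by the work of Correia, Pacheco and Svensson \cite{CPS}, into the Cayley plane $\Oc P^2$.

The main variational application of the theory is the theorem of Burstall, Rawnsley and Salamon \cite{BRS,BR}. Let $N$ be an irreducible simply connected compact symmetric space. Then every stable harmonic map $S^2\to N$ is a holomorphic map into a Hermitian symmetric space that is totally geodesically immersed in $N$, and it is constant if $\pi_2(N)=0$. Does stability force holomorphicity in every genus? This is known when $N$ is Hermitian \cite{BBBR}, see also \cite{OU}, and when the identity map of $N$ is unstable \cite{HW,Oh}, as it is for the Cayley plane. To our knowledge the remaining cases, which include all the exceptional groups, have been open; recent work on the second variation, such as \cite{BM,Kr}, deals with spheres or isotropic surfaces. We answer the question for every $N$.

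\begin{thm-intro}[\ref{th:class}]
Let $N$ be an irreducible simply connected compact symmetric space.
\begin{enumerate}
\item[(i)] If $N$ is one of
\begin{equation}\label{list}
\begin{gathered}
S^n\ (n\geq3),\quad \SU(n),\quad \Sp(n),\quad G_2,\quad \SU(2n)/\Sp(n),\\
\Sp(p+q)/(\Sp(p)\times\Sp(q)),\quad E_6/F_4,\quad \Oc P^2,
\end{gathered}
\end{equation}
then every stable harmonic map from a compact Riemann surface to $N$ is constant.
\item[(ii)] If $N$ is Hermitian, then every such map is holomorphic or antiholomorphic.
\item[(iii)] In all other cases, given $\eps>0$, every compact Riemann surface of genus at least $2$ has a finite unbranched cover $M$ with a stable harmonic map $M\to N$ which is null-homotopic, is not weakly conformal and has $\eps$-dense image. Such maps also exist on a non-empty open set of surfaces of each sufficiently large genus.
\end{enumerate}
\end{thm-intro}

The new parts are (iii) and the case of $G_2$. Part (iii) covers the groups $\Spin(n)$, $n\ge7$, $F_4$, $E_6$, $E_7$ and $E_8$, where all stable harmonic spheres are constant. Its maps are not nilconformal, so no twistor construction produces them. They come from Theorem \ref{th:transfer}, which holds for any closed Riemannian target and turns a strictly stable harmonic map of a manifold of any dimension into stable harmonic maps of surfaces. We apply it to the identity of $N$. The proof uses the principle of Kohn and Sternberg \cite{KS} that strict local minimizers survive variational convergence. It also borrows two ideas from spectral geometry: graphs approximate manifolds \cite{BIK}, and surfaces approximate graphs \cite{CC}.

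One might still hope that the theorem of \cite{BRS} extends to conformal maps that are stable for the area, which is a much stronger condition. This also fails.

\begin{thm-intro}[\ref{th:minimal}]
Each of the simply connected compact groups $E_6$, $E_7$, $E_8$, with a bi-invariant metric, contains closed orientable embedded minimal surfaces of arbitrarily large genus which are stable for the area and whose Jacobi fields all come from Killing fields.
\end{thm-intro}

These surfaces are null-homotopic, and they persist when the metric is perturbed (Corollary \ref{co:perturb}). They are abelian covers of the genus $3$ curve $y^3=x^4-x$, whose Jacobian we identify with a maximal torus of $E_6$. That this torus is itself stable was found by Mashimo and Tasaki \cite{MT}. We pass from the torus to curves in it by a Bloch decomposition, as in the spectral theory of abelian covers \cite{KoSu}. The Jacobi fields inside the torus are governed by multiplication of sections, as in \cite{AM}, and we exclude the unwanted ones by the Manin--Mumford theorem.

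It follows that the spaces \eqref{list} are exactly the irreducible simply connected ones with no closed stable minimal surface, except possibly for $\Spin(n)$, $n\geq7$, and $F_4$ (Corollary \ref{co:area}). For these groups we settle the question for the energy but not for the area. We give no explicit bound on the genus in either theorem.

The plan is as follows. Section \ref{se:second} recalls the second variation and treats $G_2$. In Section \ref{se:genus} we construct stable harmonic maps of high genus and complete the classification. Section \ref{se:minimal} contains the construction of stable minimal surfaces. The first eigenvalues of symmetric spaces are listed in Appendix \ref{ap:eigen}, and the facts we need about $E_6$ in Appendix \ref{ap:E6}.

As for conventions, manifolds are connected, Laplacians are non-negative, and compact Lie groups carry bi-invariant metrics. The names of the exceptional groups refer to their simply connected compact forms. The complexification of $V$ is written $V^\cn$, and inner products are extended to it as Hermitian ones.

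\section{The second variation}\label{se:second}

In this section we set up the second variation and describe the cases in which stable maps are rigid. General references are \cite{BR,Sm}.

\subsection{Stable maps into Lie groups and symmetric spaces}

Let $u:X\to N$ be a harmonic map of closed Riemannian manifolds, that is, a critical point of $E(u)=\frac12\int_X|\d u|^2$. The Hessian of $E$ at $u$ is
$$
I(V)=\int_X|\nabla V|^2-\tr\langle R(V,\d u)\d u,V\rangle=\int_X\langle JV,V\rangle\qquad(V\in\Gamma(u^{-1}TN)).
$$
The map is \emph{stable} if $I\geq0$. In that case $I(V)=0$ if and only if $V$ is a \emph{Jacobi field}, i.e., $JV=0$. We call $u$ \emph{strictly stable} if it is stable and every Jacobi field has the form $Y\circ u$ for a Killing field $Y$ of $N$.

For a minimal surface the same words refer to the Hessian of the area on normal fields and to the normal components of Killing fields. A stable minimal surface, parametrized conformally, is a stable harmonic map \cite[Theorem 1.1]{EM}.

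Let $G$ be a compact Lie group and $\varphi:M\to G$ a map, and put $\theta=\varphi^{-1}\d\varphi$. Then $\varphi$ is harmonic if and only if $\d^*\theta=0$. Left translation identifies vector fields along $\varphi$ with functions $s:M\to\g$. The connection becomes $\d+\frac12\ad\theta$ and the curvature term becomes $\frac14|[\theta,s]|^2$, so that
\begin{equation}\label{eq:group}
I(s)=\int_M\langle \d s+[\theta,s],\d s\rangle,\qquad Js=\d^*(\d s+[\theta,s]).
\end{equation}

Now let $N$ be an irreducible simply connected compact symmetric space. Denote its Einstein constant by $\rho$ and the first positive eigenvalue of its Laplacian by $\lambda_1$.

\begin{proposition}\label{pr:known}
\leavevmode
\begin{enumerate}
\item[(i)] \cite{HW,Oh} If $\lambda_1<2\rho$, every stable harmonic map from a closed manifold to $N$ is constant.
\item[(ii)] \cite{BBBR} If $N$ is Hermitian, every stable harmonic map from a compact Riemann surface to $N$ is holomorphic or antiholomorphic.
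\item[(iii)] \cite{Sm} If $\lambda_1>2\rho$, the identity map of $N$ is strictly stable.
\end{enumerate}
\end{proposition}

We recall the reason for (iii). The Jacobi operator of the identity is $\Delta-2\rho$ on $1$-forms, and it preserves the Hodge decomposition. On exact forms it is at least $\lambda_1-2\rho$. For a divergence-free field $V$, Yano's formula gives $I(V)=\frac12\int|\mathcal L_Vh|^2$, where $h$ is the metric.

By Appendix \ref{ap:eigen}, the only space to which no part of Proposition \ref{pr:known} applies is the group $G_2$.

\subsection{The group $G_2$}

Here the averaging method of Lawson and Simons \cite{LS} gives zero, as it does in the Hermitian case \cite{BBBR}, and we must analyse the case of equality.

\begin{proposition}\label{pr:G2}
Every stable harmonic map $\varphi$ from a compact Riemann surface to $G_2$ is constant.
\end{proposition}

\begin{proof}
Regard $G_2$ as a subgroup of $\SO(7)$ and give $\mathrm{End}(\rn^7)$ the inner product $\tr(A^TB)$. Let $\pi$ be the orthogonal projection onto $\g_2$; it commutes with $\ad\g_2$. Let $(e_a)$ be an orthonormal basis of $\g_2$. The Killing form of $\g_2$ is four times the trace form, so $\sum e_a^2=-2$ and $\sum(\ad e_a)^2=-4$ on $\g_2$. Expanding the second identity gives
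\begin{equation}\label{eq:casimir}
\sum_ae_aYe_a=0\qquad(Y\in\g_2).
\end{equation}

At a point of the surface, let $\theta_1,\theta_2$ be the values of $\theta$ on an orthonormal frame. Define a self-adjoint operator on $\mathrm{End}(\rn^7)$ by $\Theta(B)=\theta_1B\theta_1+\theta_2B\theta_2$. For a constant matrix $A$, put $B=\varphi^{-1}A$ and $s_A=\pi(B)$. From $\d B=-\theta B$, $\d^*\theta=0$ and \eqref{eq:group} we get
$$
Js_A=\sum_k\big(-\pi(\theta_k^2B)+[\theta_k,\pi(\theta_kB)]\big)=-\pi\Theta(B).
$$
When $A$ runs through an orthonormal basis of $\mathrm{End}(\rn^7)$, so does $B$. Hence, by \eqref{eq:casimir},
$$
\sum_A\langle Js_A,s_A\rangle=-\tr(\pi\Theta)=\sum_{k,a}\tr(\theta_ke_a\theta_ke_a)=0.
$$
By stability each $s_A$ is a Jacobi field. Thus $\pi\Theta=0$ at every point, and taking adjoints, $\Theta\pi=0$. With $Z=\theta_1-\i\theta_2$ this says
$$
ZYZ^*+Z^*YZ=0\qquad(Y\in\g_2^\cn).
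$$

Put $Y=Z$, multiply by $Z^*$ and take the trace. This gives $\tr(Z^2(Z^2)^*)=0$, so $Z^2=0$. Now $Y=[Z,Z^*]$ gives $(ZZ^*)^2=(Z^*Z)^2$. Multiplying on the left by $ZZ^*$, we obtain $(ZZ^*)^3=0$, and therefore $Z=0$.
\end{proof}

\section{Stable harmonic maps of high genus}\label{se:genus}

In this section we prove the following result, in which the target need not be symmetric, and deduce the classification from it.

\begin{theorem}\label{th:transfer}
Let $u:X\to N$ be a non-constant strictly stable harmonic map of closed Riemannian manifolds, and let $\eps>0$. Call a compact Riemann surface $M$ admissible if there is a non-constant stable harmonic map $\varphi:M\to N$ with $E(\varphi)<\eps$ such that every point of $u(X)$ lies within distance $\eps$ of $\varphi(M)$. Then:
\begin{enumerate}
\item[(a)] every compact Riemann surface of genus at least $2$ has an admissible finite unbranched cover;
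\item[(b)] in each sufficiently large genus, the admissible surfaces contain a non-empty open subset of the moduli space.
\end{enumerate}
\end{theorem}

Embed $N$ isometrically in some $\rn^d$ and write $d_N$ for its intrinsic distance. Let
$$
\O=\{g\circ u:\ g\text{ an isometry of }N\}\subset L^2(X,\rn^d).
$$
This set is compact, and $\dist(\cdot,\O)$ will denote the $L^2$-distance from it. We show that $\O$ is surrounded by an energy barrier. We then carry the barrier over to a graph, and from the graph to a surface.

\subsection{The barrier}

\begin{lemma}\label{le:barrier}
There is $\delta_0>0$ such that $E(v)>E(u)$ for all $v\in W^{1,2}(X,N)$ with $0<\dist(v,\O)\leq\delta_0$.
\end{lemma}

\begin{proof}
Let $B$ be the second fundamental form of $N\subset\rn^d$. For $p,q\in N$, split $w=q-p$ into its tangent and normal parts at $p$. Uniformly in $p$ and $q$ we have
$$
w^\perp=\tfrac12B(w^\top,w^\top)+O(|w|^3).
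$$
Let $u'\in\O$, $v\in W^{1,2}(X,N)$ and $w=v-u'$. Since $u'$ is harmonic, $\Delta u'$ is normal to $N$, and so
\begin{equation}\label{eq:expansion}
\begin{split}
2\big(E(v)-E(u')\big)&=\int_X|\d w|^2+2\langle\Delta u',w\rangle\\
&=\int_X|\d w|^2+\langle\Delta u',B(w^\top,w^\top)\rangle+O(|w|^3).
\end{split}
\end{equation}
In particular, the Hessian at $u'$ is $I(V)=\int|\d V|^2+\langle\Delta u',B(V,V)\rangle$.

Suppose the lemma fails. Then there are $v_j\notin\O$ with $E(v_j)\le E(u)$ and $r_j=\dist(v_j,\O)\to0$. Let $u_j\in\O$ be a nearest point to $v_j$ and put $w_j=v_j-u_j$. Then $w_j$ is $L^2$-orthogonal to $Y\circ u_j$ for every Killing field $Y$. The $w_j$ are uniformly bounded, so by \eqref{eq:expansion} the functions $V_j=w_j/r_j$ are bounded in $W^{1,2}$.

Pass to a subsequence such that $u_j\to u_\infty\in\O$ smoothly, $w_j\to0$ almost everywhere, and $V_j\to V$ weakly in $W^{1,2}$ and strongly in $L^2$. Then $\|V\|_{L^2}=1$. Since $\|V_j^\perp\|_{L^1}=O(r_j)$, the field $V$ is tangent to $N$ along $u_\infty$. Since $|V_j|^2$ converges in $L^1$, we have $\int|w_j||V_j|^2\to0$. Dividing \eqref{eq:expansion} by $r_j^2$ and passing to the limit therefore gives $I(V)\leq0$. By strict stability, $V=Y\circ u_\infty$ for a Killing field $Y$. But $V$ is orthogonal to all such fields, a contradiction.
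\end{proof}

\subsection{Weighted graphs}

Given a measurable partition $X=X_1\sqcup\dots\sqcup X_n$, we identify $f\in(\rn^d)^n$ with the step function equal to $f_i$ on $X_i$.

\begin{lemma}\label{le:graph}
Let $0<\delta\leq\delta_0$. There are a partition with $n\geq2$, numbers $c_{ij}=c_{ji}>0$ and $\eta>0$, and a point $y\in N^n$ such that:
\begin{enumerate}
\item[(i)] $\frac12\sum_{i<j}c_{ij}|f_i-f_j|^2>E(u)+2\eta$ for all $f\in N^n$ with $\dist(f,\O)=\delta$;
\item[(ii)] $\frac12\sum_{i<j}c_{ij}\,d_N(y_i,y_j)^2<E(u)+\eta$ and $\dist(y,\O)<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_t$ be the heat kernel of $X$ and $0=\mu_0<\mu_1\leq\dots$ the eigenvalues of $X$. For $v\in L^2(X,\rn^d)$, with coefficients $\hat v(k)$ in an orthonormal eigenbasis, set
$$
E_t(v)=\frac1{4t}\iint h_t(x,x')|v(x)-v(x')|^2=\frac12\sum_k\frac{1-e^{-t\mu_k}}t\,|\hat v(k)|^2.
$$
We claim that there are $\eta,t_0>0$ such that $E_t(v)>E(u)+2\eta$ whenever $t<t_0$ and $v:X\to N$ is measurable with $\dist(v,\O)=\delta$.

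Otherwise there are $t_j\to0$ and such maps $v_j$ with $\limsup E_{t_j}(v_j)\leq E(u)$. As $(1-e^{-t\mu})/t$ increases with $\mu$, for each $K\geq1$ we get
$$
\limsup_j\sum_{k\geq K}|\hat v_j(k)|^2\leq 2E(u)/\mu_K.
$$
So a subsequence converges in $L^2$ to a map $v:X\to N$ with $\dist(v,\O)=\delta$. By Fatou's lemma, $v\in W^{1,2}$ and $E(v)\leq E(u)$. This contradicts Lemma \ref{le:barrier} and proves the claim.

Next, $d_N(p,q)^2=|p-q|^2+O(|p-q|^4)$ on $N\times N$. The smooth function $|u(x)-u(x')|^4$ vanishes to fourth order on the diagonal, so its integral against $h_t$ is $o(t)$. Also $E_t(u)\le E(u)$. We may therefore fix $t<t_0$ with
$$
\frac1{4t}\iint h_t(x,x')\,d_N(u(x),u(x'))^2<E(u)+\eta.
$$
Choose a partition into sets of positive measure and points $x_i\in X_i$, and put
$$
y_i=u(x_i),\qquad c_{ij}=\frac1t\int_{X_i}\int_{X_j}h_t.
$$
The sum in (i) is exactly $E_t(f)$, so (i) holds. By uniform continuity, (ii) holds when the $X_i$ have small enough diameter.
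\end{proof}

\subsection{From graphs to surfaces}

Let $M_0$ be a compact Riemann surface and $\gamma$ a smooth non-separating simple closed curve on it. Cutting along $\gamma$ gives a surface $W$ with two boundary circles $\gamma^-$ and $\gamma^+$. Let $W_\ell$ consist of $\ell$ copies of $W$ in a row, with $\gamma^+$ of each copy glued to $\gamma^-$ of the next. We again call its ends $\gamma^\pm$. These surfaces will serve as edges.

Let $\omega$ be the harmonic $1$-form on $M_0$ whose periods are the intersection numbers with $\gamma$. On $W_\ell$ it has a primitive $h$, and we choose the sign so that $h$ increases by $1$ from each copy to the next. Orient $\gamma$ as the boundary circle $\gamma^+$. By Stokes' theorem,
$$
\kappa:=\int_W|\omega|^2=\int_{\partial W}h*\omega=\int_\gamma*\omega.
$$
For $f\in W^{1,2}(W_\ell,\rn^d)$, define the weighted means $m^\pm(f)=\kappa^{-1}\int_{\gamma^\pm}f*\omega$.

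\begin{lemma}\label{le:wire}
For every such $f$,
$$
\int_{W_\ell}|\d f|^2\geq\frac\kappa\ell\,|m^+(f)-m^-(f)|^2.
$$
For large $\ell$ there is a Lipschitz function $\chi_\ell:W_\ell\to[0,1]$, equal to $0$ on $\gamma^-$ and to $1$ on $\gamma^+$, with $\int|\d\chi_\ell|^2\leq(1+o(1))\kappa/\ell$.
\end{lemma}

\begin{proof}
By Stokes' theorem, $\int_{W_\ell}\d f\wedge*\omega=\kappa(m^+(f)-m^-(f))$. Since $\int_{W_\ell}|\omega|^2=\kappa\ell$, the inequality follows from Cauchy--Schwarz. For a constant $h_0$ independent of $\ell$, we may assume that $|h|\leq h_0$ on $\gamma^-$ and $|h-\ell|\leq h_0$ on $\gamma^+$. Take $\chi_\ell$ to be $(h-h_0)/(\ell-2h_0)$, truncated to $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
We may assume that $2\eps$ is less than the diameter of $u(X)$. Choose $\eps'>0$ such that $d_N(p,q)<\eps/2$ whenever $|p-q|<2\eps'$. Choose $r>0$ such that $d_N(u(x),u(x'))<\eps/2$ whenever $x'\in B_r(x)$. Finally choose $\delta\in(0,\delta_0]$ with $\delta^2<\eps'^2\,\mathrm{vol}\,B_r(x)$ for all $x$, and apply Lemma \ref{le:graph}.

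\emph{The surfaces.} Fix compact connected bordered surfaces $\Sigma_1,\dots,\Sigma_n$ with metrics, each bounded by $n-1$ copies of $\gamma^+$ and $n-1$ copies of $\gamma^-$. For large $L$ put $\ell_{ij}=\lceil2\kappa L/c_{ij}\rceil$. For each ordered pair $i\neq j$, join a circle $\gamma^+$ of $\Sigma_i$ to a circle $\gamma^-$ of $\Sigma_j$ by a copy of $W_{\ell_{ij}}$, always gluing $\gamma^+$ to $\gamma^-$ and using each circle once. Call the resulting closed surface $M_L$. We make two choices of the pieces.

For (a), let $M_0$ be the given surface. As its genus is at least $2$, it contains disjoint simple closed curves $\gamma$, $\gamma'$ with connected complement. Let each $\Sigma_i$ be the connected $(n-1)$-fold cyclic cover of $W$ obtained by cutting along $\gamma'$. Then $M_L$ is an unbranched cover of $M_0$.

For (b), let $M_0$ be a flat torus and $\gamma$ a geodesic, so that $W_\ell$ is a flat cylinder. Let the $\Sigma_i$ have cylindrical ends, with $\Sigma_1$ of any genus $k\geq0$ and the others of genus $0$. Then $M_L$ has genus $k+(n-1)^2$ for every $L$.

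\emph{The barrier on $M_L$.} For $v\in W^{1,2}(M_L,N)$, let $\bar v\in(\rn^d)^n$ be the list of the mean values of $v$ on the $\Sigma_i$. Suppose that
\begin{equation}\label{eq:low}
L\,E(v)\leq E(u)+2\eta.
\end{equation}
The Poincar\'e and trace inequalities on the fixed surface $\Sigma_i$ show that $v-\bar v_i$ is $O(L^{-1/2})$ in $L^2(\Sigma_i)$ and in $L^2(\partial\Sigma_i)$. Hence $\bar v_i$ lies within $O(L^{-1/2})$ of a value of $v$, and also of the weighted means of $v$ on the boundary circles of $\Sigma_i$. Two edges join $\Sigma_i$ and $\Sigma_j$, and $\kappa L/\ell_{ij}\to c_{ij}/2$. So Lemma \ref{le:wire} gives
$$
L\,E(v)\geq\frac12\sum_{i<j}c_{ij}|\bar v_i-\bar v_j|^2-o(1)\qquad(L\to\infty),
$$
uniformly in $v$. It follows that, for large $L$,
\begin{equation}\label{eq:wall}
\text{no map satisfying \eqref{eq:low} has }\dist(\bar v,\O)=\delta.
\end{equation}
Indeed, a limit of such $\bar v$ would lie in $N^n$ and contradict Lemma \ref{le:graph}(i).

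\emph{The minimizer.} Let $v_0$ be equal to $y_i$ on $\Sigma_i$. On the edge from $\Sigma_i$ to $\Sigma_j$, let it be $\chi_{\ell_{ij}}$ followed by a shortest geodesic $[0,1]\to N$ from $y_i$ to $y_j$. By Lemmas \ref{le:wire} and \ref{le:graph}(ii), for large $L$ we have $L\,E(v_0)<E(u)+\eta$, and $v_0$ belongs to
$$
\mathcal A=\{v\in W^{1,2}(M_L,N):\ \dist(\bar v,\O)\leq\delta\}.
$$
This set is sequentially weakly closed, so $E$ attains its minimum on it at some $\varphi$. By \eqref{eq:wall}, $\dist(\bar\varphi,\O)<\delta$. Thus $\mathcal A$ contains every $W^{1,2}$ map into $N$ that is $L^2$-close to $\varphi$. As $N$ is bounded, this includes every map that agrees with $\varphi$ outside a small enough disc. A map from a surface that minimizes energy on small discs is smooth and harmonic \cite{Mo}. Being a local minimizer, $\varphi$ is stable, and $E(\varphi)<\eps$ for large $L$.

There is an isometry $g$ with $\|\bar\varphi-g\circ u\|_{L^2}<\delta$. By the choice of $\delta$, every ball $B_r(x)$ contains a point $x'$ with $|\bar\varphi(x')-g(u(x'))|<\eps'$. For large $L$, the point $\bar\varphi(x')$ lies within $\eps'$ of $\varphi(M_L)$. So $g(u(x))$ lies within intrinsic distance $\eps$ of $\varphi(M_L)$. Hence $g^{-1}\circ\varphi$ has the required properties; it is non-constant by our assumption on $\eps$.

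This proves (a), and gives an admissible surface in each genus at least $(n-1)^2$. A small change in the conformal structure of $M_L$ multiplies the energy of every map by a factor uniformly close to $1$. A minimizer of the new energy on the same set $\mathcal A$ then still satisfies \eqref{eq:low} for the old energy, and the argument applies to it. This proves (b).
\end{proof}

\subsection{The classification}

\begin{theorem}\label{th:class}
Let $N$ be an irreducible simply connected compact symmetric space.
\begin{enumerate}
\item[(i)] If $N$ is in the list \eqref{list}, every stable harmonic map from a compact Riemann surface to $N$ is constant.
\item[(ii)] If $N$ is Hermitian, every such map is holomorphic or antiholomorphic.
\item[(iii)] In all other cases, given $\eps>0$, there are stable harmonic maps $M\to N$ which are null-homotopic, are not weakly conformal and have $\eps$-dense image. One can take for $M$ a finite unbranched cover of any given compact Riemann surface of genus at least $2$, or any member of a non-empty open set of surfaces of each sufficiently large genus.
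\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (ii) follow from Propositions \ref{pr:known} and \ref{pr:G2} and Appendix \ref{ap:eigen}. In the other cases $\lambda_1>2\rho$, so Theorem \ref{th:transfer} applies to the identity of $N$. We obtain non-constant stable maps $\varphi$ with $\eps$-dense image and $\mathrm{Area}(\varphi)\leq E(\varphi)<\eps$, and we are free to decrease $\eps$.

By the monotonicity formula, the areas of closed branched minimal surfaces in $N$ have a positive lower bound. So $\varphi$ is not weakly conformal when $\eps$ is small. An integral cycle of sufficiently small mass in a closed manifold is a boundary \cite{FF}, so $\varphi_*[M]=0$ in $H_2(N,\zn)$. Since $N$ is simply connected, this class determines the homotopy class of $\varphi$.
\end{proof}

\begin{corollary}
A compact symmetric space receives no non-constant stable harmonic map from any compact Riemann surface if and only if it is a Riemannian product of spaces from the list \eqref{list}.
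\end{corollary}

\begin{proof}
If the space is not simply connected, choose a map from a torus that is non-trivial on $\pi_1$. The energy has a smooth minimizer among maps with the same action on $\pi_1$ \cite{SU,SY}, and this is stable and non-constant. If the space is simply connected, it is a product of irreducible ones. A map into a product is stable harmonic exactly when all its components are. Now apply Theorem \ref{th:class}, noting that a Hermitian factor contains holomorphic spheres, which are stable.
\end{proof}

\section{Stable minimal surfaces in $E_6$, $E_7$ and $E_8$}\label{se:minimal}

Throughout this section $G$ is one of $E_6$, $E_7$, $E_8$, and $T$ is a maximal torus of the standard subgroup $E_6\subset G$. Thus $T$ is flat, totally geodesic and of dimension $6$. Let $\t$ be its Lie algebra and $P\subset\t^*$ its weight lattice, so that the characters of $T$ are the $e^{\i\mu}$ with $\mu\in P$. We scale the metric so that roots have squared length $2$. By Appendix \ref{ap:E6},
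\begin{equation}\label{eq:lengths}
|\mu|^2\geq\tfrac43\quad(0\neq\mu\in P),\qquad|\alpha|^2\leq2\quad(\alpha\text{ a weight of $T$ on }\g^\cn).
\end{equation}
We construct the surfaces in \S\ref{ss:curve} and study their second variation in \S\ref{ss:tangent} and \S\ref{ss:normal}. The result is the following.

\begin{theorem}\label{th:minimal}
The torus $T$ contains closed orientable embedded surfaces of arbitrarily large genus that are strictly stable minimal surfaces of $G$.
\end{theorem}

\subsection{The surfaces}\label{ss:curve}

Let $C$ be the smooth plane quartic with affine equation $y^3=x^4-x$, and let $K$ be its canonical bundle. Embed $C$ in its Jacobian $A$ by the Abel--Jacobi map based at $(0,0)$. Put $\zeta=e^{2\pi\i/9}$. The automorphism $\sigma(x,y)=(\zeta^3x,\zeta y)$ acts on the basis
\begin{equation}\label{eq:forms}
\frac{\d x}{y^2},\qquad\frac{\d x}{y},\qquad\frac{x\,\d x}{y^2}
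\end{equation}
of $H^0(K)$ with eigenvalues $\zeta,\zeta^2,\zeta^4$. So $A$ has complex multiplication by $\zn[\zeta]$, of type $\{1,2,4\}$. The only proper CM subfield of $\qn(\zeta)$ is $\qn(\zeta^3)$, and it induces the types $\{1,4,7\}$ and $\{2,5,8\}$. The type of $A$ is therefore primitive, which means that $A$ is simple \cite[\S8]{Sh}.

By the Manin--Mumford theorem, proved by Raynaud \cite{Ra}, a proper closed subvariety of a simple complex abelian variety contains only finitely many torsion points. We apply this to the surface
$$
C-C=\{\O_C(q-p):\ p,q\in C\}\subset\Pic^0(C)\cong A,
$$
and fix a common multiple $m\geq1$ of the orders of its torsion points.

By Appendix \ref{ap:E6}, $T$ has an isometric automorphism $w$ with $w^6+w^3+1=0$. Thus $\pi_1(T)$ and $\pi_1(A)$ are torsion-free modules of rank one over the principal ideal domain $\zn[\zeta]$, and so are isomorphic. We use an isomorphism to identify the real tori $T$ and $A$, with $w$ corresponding to $\sigma$.

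Under $w$, the space $\t$ splits into three inequivalent irreducible planes $\t_1,\t_2,\t_4$, which are mutually orthogonal. The complex structure of $A$ commutes with $w$, so it acts on each plane as a rotation through a right angle. Hence it makes $T$, with the metric induced from $G$, a flat K\"ahler manifold.

A non-zero $\xi\in\zn[\zeta]$ defines a holomorphic covering $\xi:T\to T$. Set
$$
S=\xi^{-1}(C)\subset T.
$$
This is a smooth complex curve in $T$, and hence an embedded minimal surface in $G$. It is connected, because $\pi_1(C)\to\pi_1(T)$ is onto, and its genus is $2\deg\xi+1$.

It remains to choose $\xi$. Restriction of invariant forms identifies $\t^*$ with the space of real harmonic $1$-forms on $C$, and $P$ with the lattice $P_C$ of forms with periods in $2\pi\zn$. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$-product and norm on $C$, using any fixed conformal metric. For $\mu\in\t^*$, let $\mu_\xi$ be the harmonic form on $C$ with $\xi^*\mu_\xi=\mu|_S$. The $L^2$-product of $1$-forms is $\sigma$-invariant, so there are constants $h_1,h_2,h_4>0$ with
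$$
\|\mu_\xi\|^2=\sum_{j=1,2,4}h_j^2\,|\mu_j|^2/|\xi^{(j)}|^2.
$$
Here $\mu_j=\mu|_{\t_j}$, and $\xi^{(j)}$ is the image of $\xi$ under $\zeta\mapsto\zeta^j$. The map $\xi\mapsto(\xi^{(1)},\xi^{(2)},\xi^{(4)})$ embeds $\zn[\zeta]$ as a lattice in $\cn^3$. For each large $R$ we may therefore choose $\xi\in1+m\zn[\zeta]$ at a bounded distance from $R(h_1,h_2,h_4)$. Then $\deg\xi\to\infty$ as $R\to\infty$, and for large $R$,
\begin{equation}\label{eq:xi}
\deg\xi\equiv1\pmod m,\qquad\tfrac{10}{11}|\mu|^2\leq R^2\|\mu_\xi\|^2\leq\tfrac{12}{11}|\mu|^2\quad(\mu\in\t^*).
\end{equation}

The normal bundle of $S$ in $G$ is the sum of its normal bundle in $T$ and the bundle $S\times\t^\perp$. Since $T$ is totally geodesic, this splitting is parallel and is preserved by the curvature term of the Jacobi operator, and the second fundamental form of $S$ takes values in the first summand. So the Hessian of the area is the direct sum of two forms. The first is the Hessian of the area in $T$. The second is the form $I$ of \eqref{eq:group} on $\t^\perp$-valued functions, where $\varphi$ is the inclusion of $S$.

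\subsection{Variations tangent to the torus}\label{ss:tangent}

For a compact complex submanifold of a K\"ahler manifold, the Hessian of the volume is non-negative and its kernel consists of the holomorphic normal fields \cite[\S3.5]{Si}. We show that for $S\subset T$ these all come from translations. Let $\N$ be the normal bundle of $C$ in $T$.

\begin{lemma}\label{le:rigid}
We have $h^0(\N)=3$, and $h^0(\N\otimes\chi)=0$ for all $\chi\in\Pic^0(C)$ outside $C-C$.
\end{lemma}

\begin{proof}
Twist the sequence $0\to K^{-1}\to H^0(K)^*\otimes\O_C\to\N\to0$ by $\chi\in\Pic^0(C)$ and use Serre duality. This gives $h^0(\N\otimes\chi)=3h^0(\chi)+\dim\operatorname{coker}\mathsf m_\chi$, where
$$
\mathsf m_\chi:H^0(K)\otimes H^0(K\chi^{-1})\to H^0(K^2\chi^{-1})
$$
is multiplication. The target has dimension $6$. If $\chi$ is trivial, $\mathsf m_\chi$ is onto because the quartic $C$ lies on no conic.

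Let $\chi\notin C-C$ and put $F=K\chi^{-1}$. By Riemann--Roch, $h^0(F)=2$ and $h^0(F(-p))=1+h^0(\chi(p))=1$ for all $p\in C$. So $F$ has no base points, and there is an exact sequence
$$
0\to F^{-1}\to H^0(F)\otimes\O_C\to F\to0.
$$
Twisting by $K$ shows that $\ker\mathsf m_\chi\cong H^0(\chi)=0$. As its source also has dimension $6$, the map $\mathsf m_\chi$ is onto.
\end{proof}

The normal bundle of $S$ in $T$ is $\xi^*\N$, and
$$
H^0(S,\xi^*\N)=\bigoplus_\chi H^0(C,\N\otimes\chi),
$$
where $\chi$ runs through the flat unitary line bundles on $C$ given by the characters of the deck group $\ker\xi$. Since $S$ is connected, exactly one of these is holomorphically trivial. The others have orders greater than $1$ that divide $\deg\xi$. By \eqref{eq:xi} these orders are prime to $m$, so the bundles lie outside $C-C$. By Lemma \ref{le:rigid}, the only holomorphic normal fields of $S$ come from translations of $T$, and these extend to isometries of $G$.

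\subsection{Variations normal to the torus}\label{ss:normal}

The space $(\t^\perp)^\cn$ has an orthonormal basis of weight vectors, and $I$ is diagonal with respect to it. If $X_\alpha$ is one of them, of weight $\alpha$ (possibly zero), then by \eqref{eq:group},
$$
I(fX_\alpha)=\re\int_S\langle\d f+\i\alpha f,\d f\rangle\qquad(f:S\to\cn).
$$
This form is invariant under $\ker\xi$, so we may treat each isotypic component separately. Such a component consists of the functions $f=e^{\i\mu}\,(g\circ\xi)$ with $g:C\to\cn$, for some $\mu\in P$. We are free to change $\mu_\xi$ by any element of $P_C$. We may thus assume that $\mu_\xi$ lies in the compact set
$$
D=\{a:\ \|a\|\leq\|a-a'\|\text{ for all }a'\in P_C\}
$$
of harmonic forms, whose only lattice point is $0$. Putting $\nu=\mu+\alpha$, we have
$$
I(fX_\alpha)=\deg\xi\cdot Q_{\mu_\xi,\nu_\xi}(g),\qquad Q_{a,b}(g)=\re\int_C\langle\d g+\i ag,\d g+\i bg\rangle.
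$$

\begin{lemma}\label{le:bloch}
There are $r_0,c_0>0$, depending only on $C$, such that all real harmonic forms $a,b$ with $\|a\|,\|b\|\leq r_0$ satisfy
$$
Q_{a,b}(g)\geq\tfrac14\|\d g\|^2+\big((a,b)-c_0\|a\|^2\|b\|^2\big)|g_0|^2,
$$
where $g_0$ is the mean value of $g$.
\end{lemma}

\begin{proof}
We have
$$
Q_{a,b}(g)=\|\d g\|^2+\re\int_C\langle\i(a+b)g,\d g\rangle+\int_C\langle a,b\rangle|g|^2.
$$
Since $a+b$ is coclosed, $g$ may be replaced by $g-g_0$ in the middle term. We now use the Poincar\'e inequality and the equivalence of the supremum norm and the $L^2$-norm on harmonic forms. The middle term is $O\big((\|a\|+\|b\|)\|\d g\|^2\big)$, and the last one is
$$
(a,b)|g_0|^2+O\big(\|a\|\|b\|(|g_0|\|\d g\|+\|\d g\|^2)\big).
$$
The claim follows from Young's inequality.
\end{proof}

The next lemma is where the size of the weight lattice of $E_6$ matters.

\begin{lemma}\label{le:acute}
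If $\mu$ and $\nu=\mu+\alpha$ are both non-zero, then $(\mu_\xi,\nu_\xi)\geq\frac1{10}\|\mu_\xi\|\|\nu_\xi\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:lengths}, $|\alpha|^2\leq\frac32|\mu||\nu|$. By \eqref{eq:xi} this gives $\|\alpha_\xi\|^2\leq\frac95\|\mu_\xi\|\|\nu_\xi\|$. Hence
\[
2(\mu_\xi,\nu_\xi)=\|\mu_\xi\|^2+\|\nu_\xi\|^2-\|\alpha_\xi\|^2\geq\tfrac15\|\mu_\xi\|\|\nu_\xi\|.\qedhere
\]
\end{proof}

Fix $r\in(0,r_0/2]$ with $2c_0r^2<\frac1{10}$, and write $a=\mu_\xi$ and $b=\nu_\xi$. Note that $\sup|b-a|=O(1/R)$, uniformly in $\mu$ and $\alpha$.

\subsubsection{The case $\|a\|\geq r$} On the compact set $\{a\in D:\|a\|\geq r\}$ the flat connection $\d+\i a$ has non-trivial holonomy. So there is $c_1>0$, independent of $R$, with $\|\d g+\i ag\|\geq c_1\|g\|$ for all such $a$. Since
$$
Q_{a,b}(g)\geq\|\d g+\i ag\|\big(\|\d g+\i ag\|-\sup|b-a|\,\|g\|\big),
$$
the form $Q_{a,b}$ is positive definite once $R$ is large.

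\subsubsection{The case $\|a\|<r$} For large $R$ we have $\|b\|\leq2r$, so Lemma \ref{le:bloch} applies. If $\mu,\nu\neq0$, then Lemma \ref{le:acute} and the choice of $r$ show that $Q_{a,b}$ is positive definite. If $\mu=0$ or $\nu=0$, then $Q_{a,b}(g)\geq\frac14\|\d g\|^2$, so that only constants can lie in the kernel. The corresponding fields are the multiples of
$$
X_\alpha\qquad\text{and}\qquad e^{-\i\alpha}X_\alpha=\Ad(\varphi^{-1})X_\alpha.
$$
These are the restrictions of a left-invariant and a right-invariant complex vector field on $G$, whose real and imaginary parts are Killing fields.

Thus, for all large $R$, both parts of the Hessian are non-negative and their kernels come from Killing fields. Theorem \ref{th:minimal} is proved. \qed

\begin{example}
Explicitly, the embedding of $S$ is $\exp\big(\xi^{-1}\int\Omega\big)$, where $\Omega$ is the vector of differentials \eqref{eq:forms} and $\t\cong\cn^3$. The group $G$ has an involution acting as $-1$ on a maximal abelian subalgebra containing $\t$. The Cartan embedding of the associated symmetric space is totally geodesic and its image contains $T$. So $S$ is also a stable minimal surface in the simply connected spaces of type $E_6/\Sp(4)$, $E_7/\SU(8)$ and $E_8/\Spin(16)$. Its derivative $\varphi^{-1}\varphi_z\in\t^\cn$ is semisimple and non-zero. It is therefore conformal without being nilconformal, which cannot happen in the Cayley plane \cite{CPS}.
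\end{example}

\subsection{Consequences}

\begin{corollary}\label{co:perturb}
Every Riemannian metric on $E_6$, $E_7$ or $E_8$ that is sufficiently $C^\infty$-close to a bi-invariant one has a closed embedded stable minimal surface.
\end{corollary}

\begin{proof}
We use the standard reduction along a non-degenerate critical manifold, cf.\ \cite{Wh}. The images of $S$ under the isometries of $G$ form a compact manifold $\mathcal S$. For $S'\in\mathcal S$, let $\mathcal V_{S'}$ be the space of $C^{2,1/2}$ normal fields that are $L^2$-orthogonal to the Killing fields. Every surface close to $\mathcal S$ is the graph of a small element of some $\mathcal V_{S'}$.

By Theorem \ref{th:minimal}, the Hessian of the area is positive definite on $\mathcal V_{S'}$. By the implicit function theorem, the area for a nearby metric, restricted to $\mathcal V_{S'}$, has a unique critical point near $0$. It is smooth, is the minimum on a ball of fixed radius, and depends continuously on $S'$ and on the metric. Choose $S'\in\mathcal S$ for which this minimum is least. The resulting surface has least area among all nearby surfaces.
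\end{proof}

\begin{corollary}\label{co:area}
Let $N$ be an irreducible simply connected compact symmetric space other than $\Spin(n)$, $n\geq7$, and $F_4$. Then $N$ contains a closed orientable stable minimal surface, possibly branched, if and only if $N$ is not in the list \eqref{list}.
\end{corollary}

\begin{proof}
The spaces \eqref{list} contain none by Theorem \ref{th:class}(i). If $\pi_2(N)\neq0$, some non-trivial homotopy class contains a branched sphere of least area \cite{SU}. By Appendix \ref{ap:eigen}, the only remaining spaces are $E_6$, $E_7$ and $E_8$, and Theorem \ref{th:minimal} applies to them.
\end{proof}

We do not know whether the excluded groups contain closed stable minimal surfaces. Any example would have to be of a different kind:

\begin{proposition}
A stable harmonic map $\varphi$ from a compact Riemann surface to $\Spin(n)$, $n\geq7$, or to $F_4$ is constant if its image lies in a maximal torus.
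\end{proposition}

\begin{proof}
Stability is inherited by totally geodesic submanifolds containing the image, and a maximal torus of $F_4$ lies in a copy of $\Spin(9)$. So we consider $\Spin(n)$. Let $\pm\epsilon_j$ be the non-zero weights of the vector representation, and let $a_j=\epsilon_j(\theta)$, a harmonic $1$-form. For $j\neq k$, take the root $\alpha=\pm\epsilon_k-\epsilon_j$ and the field $s=(e^{\i\epsilon_j}\circ\varphi)X_\alpha$. By \eqref{eq:group}, $Js=\pm\langle a_j,a_k\rangle s$. Since both signs occur, stability forces $I(s)=0$, hence $Js=0$ and $\langle a_j,a_k\rangle=0$ pointwise. Non-zero harmonic forms on a surface have isolated zeros, so at most two of the $a_j$ are non-zero. After a translation, $\varphi$ then takes values in $\Spin(4)=S^3\times S^3$, and it is constant by Theorem \ref{th:class}(i).
\end{proof}

\appendix

\section{First eigenvalues of symmetric spaces}\label{ap:eigen}

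In this appendix we record the ratio $\lambda_1/2\rho$ for the irreducible simply connected compact symmetric spaces $G/K$. Tables can be found in \cite{Ur,CH}. Normalize the Casimir operator of $G$ to be $1$ on the adjoint representation. Then $\lambda_1/2\rho$ is its least value on a non-trivial irreducible representation with a $K$-fixed vector. For a group, it is twice the least value on a non-trivial irreducible representation.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|c||l|c}
S^n,\ n\geq3&\frac n{2n-2}&\Spin(7)&\frac{21}{20}\\
\SU(n)&\frac{n^2-1}{n^2}&\Spin(n),\ n\geq8&\frac{n-1}{n-2}\\
\Sp(n)&\frac{2n+1}{2n+2}&F_4&\frac43\\
\SU(2n)/\Sp(n)&\frac{(n-1)(2n+1)}{2n^2}&E_6&\frac{13}9\\
\frac{\Sp(p+q)}{\Sp(p)\times\Sp(q)}&\frac{p+q}{p+q+1}&E_7&\frac{19}{12}\\
E_6/F_4&\frac{13}{18}&E_8&2\\
\Oc P^2&\frac23&\SU(n)/\SO(n),\ n\geq3&\frac{(n-1)(n+2)}{n^2}\\
G_2,\ \text{Hermitian}&1&\frac{\SO(p+q)}{\SO(p)\times\SO(q)},\ p,q\geq3&\frac{\min(pq,\,2p+2q)}{2p+2q-4}
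\end{array}
$$
The entries on the left are less than $1$, apart from the last, and those on the right are greater than $1$.

The eight spaces not shown are non-Hermitian quotients of exceptional groups, and for them the ratio is greater than $1$. Indeed, the only non-trivial irreducible representations of exceptional groups with Casimir value at most $1$ are the adjoint ones and the smallest representations of $G_2$, $F_4$, $E_6$ and $E_7$, of dimensions $7$, $26$, $27$ and $56$. None of these has a $K$-fixed vector in the eight cases.

Finally, $\pi_2(G/K)\cong\pi_1(K)$ when $G$ is simply connected. This vanishes exactly for the groups and for the other spaces in the list \eqref{list}; see \cite{BR}.

\section{$E_6$: weights and a symmetry of order nine}\label{ap:E6}

The subgroup of $E_7$ or $E_8$ defined by the $E_6$ subdiagram is simply connected, so $P$ is the full weight lattice of $E_6$. Its shortest non-zero vectors are the weights of the two $27$-dimensional representations, which have squared length $\frac43$ \cite[Chapter 4]{CS}. A non-zero weight of $T$ on $\g^\cn$ is the restriction to $\t$ of a root of $\g$, so its squared length is at most $2$. This gives \eqref{eq:lengths}.

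Deleting the central node from the extended Dynkin diagram of $E_6$ leaves three copies of $A_2$. They span three mutually orthogonal planes whose sum is $\t$. The threefold symmetry of the extended diagram defines an isometry $\tau$ of the root lattice, of order $3$, which permutes these planes cyclically. Let $\beta$ be an element of order $3$ in the Weyl group of the first copy of $A_2$, and put $w=\beta\tau$. Then
$$
w^3=\beta\,(\tau\beta\tau^{-1})(\tau^2\beta\tau^{-2})
$$
acts on each of the three planes as a rotation of order $3$. Hence $w^6+w^3+1=0$. The kernel of $\exp:\t\to T$ is a multiple of the root lattice, so $w$ descends to an isometric automorphism of $T$.

\end{document}
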